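\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\F}{\mathbb F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\EOL}{\textsc{End-of-Line}}
\DeclareMathOperator{\score}{score}
\DeclareMathOperator{\trim}{trim}
\numberwithin{equation}{section}
\setlist{topsep=4pt,itemsep=2pt,parsep=0pt}
\title{Hardness of Approximate Nash Equilibrium below $1-2/k$\\for Every Number $k\ge3$ of Players}
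\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For every fixed $k\ge3$ and $\eps<1-2/k$, we show that finding an $\eps$-approximate Nash equilibrium of a $k$-player normal-form game requires quasipolynomial time under deterministic PPAD-ETH. No algorithm runs in time $N^{O((\log N)^{1-\xi})}$ for any fixed $\xi\in(0,1)$, where $N$ is the length of the payoff table. In particular, three-player games are hard for every $\eps<1/3$. The hard games are symmetric, have binary payoffs, and have at most two winners at every pure profile.

The bound $1-2/k$ is the exact threshold for symmetric games whose payoffs always sum to two, and is within $O(1/k^2)$ of the threshold for all symmetric games. The same lower bound holds for $(\eps,\eta)$-weak approximate equilibria whenever $(1-\eta)(1-\eps)k>2$. It also holds for $\eps$-approximate coarse correlated equilibria that are mixtures of constantly many product distributions. The reduction starts directly from \EOL{} and does not use a PCP theorem.
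\end{abstract}

\section{Introduction}\label{sec:intro}

All games in this paper are finite, have payoffs in $[0,1]$, and are given by their complete payoff tables. A mixed strategy profile is an $\eps$-approximate Nash equilibrium ($\eps$-ANE) if every unilateral deviation gains at most $\eps$. Algorithms are deterministic, and the number of players is a constant.

Finding an ANE of inverse-polynomial accuracy is PPAD-complete~\cite{DGP09,CDT09}, while constant accuracy is achievable in quasipolynomial time~\cite{LMM03}. Rubinstein~\cite{Rub16} proved that, under PPAD-ETH, quasipolynomial time is necessary for bimatrix games at some small constant accuracy. Deng, Li, Wang, and Zhang~\cite{DLWZ26} recently amplified this result to every $\eps<1$ by increasing the number of players. For large $k$, their bound on the number of players gives hardness at $\eps=1-\exp(-\Omega(\sqrt{\log k}))$. Neither result gives a numerical value of $\eps$ for any particular $k$.

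On the algorithmic side, a $(1-1/k)$-ANE of a $k$-player game can be found in polynomial time~\cite{BGR08,HRS08}. Tang, Ding, and Fang~\cite{TDF26} improve the coefficient of $1/k$ to about $1.5867$ for large $k$. For three players, Li, Li, and Deng~\cite{LLD26} reach every constant above $1/2$. This leaves a wide gap for small and large $k$ alike:
\begin{quote}
\emph{For a given number $k$ of players, how small can $\eps$ be if an $\eps$-ANE is to be found in polynomial time?}
\end{quote}

We show that, under PPAD-ETH, $\eps$ cannot be smaller than $1-2/k$. The threshold for three players therefore lies between $1/3$ and $1/2$. For large $k$ it is $1-\Theta(1/k)$, with a coefficient between $1.58$ and $2$. For symmetric games the coefficient is $2$.

\subsection{Main result and consequences}\label{subsec:results}

An instance of \EOL{} consists of circuits $S,P:\{0,1\}^\ell\to\{0,1\}^\ell$ with $P(0)=0\ne S(0)$. A solution is a string $u$ such that $P(S(u))\ne u$ or $S(P(u))\ne u\ne0$. The size $n$ of the instance is the description length of the circuits. Deterministic PPAD-ETH states that the problem requires time $2^{\widetilde\Omega(n)}$~\cite{BPR16,Rub16}. We use only that it cannot be solved in time $2^{O(n^{1-c})}$ for any fixed $c>0$.

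In a binary-payoff game, a \emph{winner} is a player with payoff one. In a symmetric $k$-player game, $U(a;\mu^{k-1})$ denotes the expected payoff of action $a$ against $k-1$ independent draws from $\mu$. Probabilities are rationals encoded in binary.

\begin{theorem}[Construction and recovery]\label{thm:main}
Fix an integer $k\ge3$ and $\delta,\gamma\in(0,1)$. There are deterministic algorithms with the following guarantees.
\begin{enumerate}[label=\textnormal{(\roman*)},leftmargin=*]
\item Given an \EOL{} instance of size $n$, the construction runs in time $2^{O(n^{1/2+\gamma})}$ and outputs a symmetric $k$-player binary-payoff game $H$ with at most two winners at every pure profile.
\item Given also a distribution $\mu$ on the actions of $H$ with
\[
 \max_a U(a;\mu^{k-1})<1-\delta,
\]
the recovery algorithm solves the instance in time polynomial in $n$ and the encoding lengths of $H$ and $\mu$.
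\end{enumerate}
\end{theorem}

The average payoff in $H$ never exceeds $2/k$. Yet every player can obtain almost one by deviating, unless the profile reveals a solution. This applies even when only some players need to be satisfied. A profile is an \emph{$(\eps,\eta)$-weak ANE} if at most $\lfloor\eta k\rfloor$ players can gain more than $\eps$~\cite{BPR16}.

We call a problem \emph{quasipolynomially hard} if it has no deterministic algorithm with running time $N^{O((\log N)^{1-\xi})}$ for any fixed $\xi\in(0,1)$, where $N$ is the length of the payoff table.

\begin{corollary}[Hardness below $1-2/k$]\label{cor:ane}
Assume deterministic PPAD-ETH and fix $k\ge3$. For every fixed $\eps<1-2/k$, finding an $\eps$-ANE of a symmetric $k$-player binary-payoff game is quasipolynomially hard. So is finding an $(\eps,\eta)$-weak ANE, for all fixed $\eps\in(0,1)$ and $\eta\in[0,1)$ with $\lceil(1-\eta)k\rceil(1-\eps)>2$.
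\end{corollary}

Put $\lambda=(1-\eta)(1-\eps)$. The hardness result of~\cite{DLWZ26} uses $\exp(O([1+\log(1/\lambda)]^2))$ players. That paper shows that more than $1/(2\lambda)$ players are necessary, and asks whether polynomially many in $1/\lambda$, or even $O(1/\lambda)$, suffice. By Corollary~\ref{cor:ane}, the hardness conclusion holds with $\lfloor2/\lambda\rfloor+1$ players. Our reduction differs from theirs in that it starts from \EOL{} rather than from an arbitrary game.

For symmetric constant-sum games, the trivial algorithm is optimal.

\begin{corollary}[An exact threshold]\label{cor:sum}
Fix $k\ge3$ and a rational $c\in[2,k)$, and consider symmetric $k$-player games whose payoffs sum to $c$ at every pure profile. Every symmetric profile is a $(1-c/k)$-ANE. Under deterministic PPAD-ETH, finding an $\eps$-ANE is quasipolynomially hard for every fixed $\eps<1-c/k$.
\end{corollary}

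The hardness also survives a bounded amount of correlation. A distribution on pure profiles is an $\eps$-approximate coarse correlated equilibrium ($\eps$-CCE) if no player gains more than $\eps$ by switching to a fixed action. It is \emph{$L$-sparse} if it is a mixture of $L$ product distributions.

\begin{corollary}[Sparse equilibria]\label{cor:sparse}
Assume deterministic PPAD-ETH. For all fixed $k\ge3$, $L\ge1$ and $\eps<1-2/k$, finding an $L$-sparse $\eps$-CCE of a $k$-player game is quasipolynomially hard.
\end{corollary}

Chen, Daskalakis, Farina, Golowich, and Platanos~\cite[Tables~1 and~2]{CDFGP26} list the case of three players, constant sparsity and constant accuracy as open, both for coarse correlated equilibria and for the stronger notion of correlated equilibrium. Corollary~\ref{cor:sparse} covers both. For two players, they find an $O(1/\eps)$-sparse $\eps$-CCE in polynomial time.

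\subsection{Proof overview}\label{subsec:overview}

It suffices to treat three players. In the $k$-player game, a player wins if it wins in every triple containing it. We therefore need a three-player game in which somebody always loses, but a deviator almost never does.

We first suppose that a player can name vertices of the \EOL{} graph. A move is a sparse vector of weights on vertices. The players receive scores that sum to zero. A move scores well if it is close to the other moves and slightly ahead of them along a vector field that vanishes only near solutions. Against any two independent moves whose mean is not near a solution, some move has expected score at least a constant $\alpha>0$.

Next we repeat this round $T$ times and reward a positive total score. If the history were public, the opponents would remain independent given the history. The deviator would gain $\alpha$ per round and win with probability close to one. However, a strategy would need a response for every vertex that might appear in the history, which makes it far too large.

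We let each player name only constantly many vertices in advance, and let it recognize only those. The difficulty is that the opponents might recognize each other's vertices when the deviator does not, and so become correlated. The deviator cannot simply name more vertices than they do. Instead, a referee chooses at random, from a rapidly growing sequence, how many vertices each player may recognize. At most of these scales, the opponents' vertices are either frequent enough for the deviator to list them all, or so rare that the opponents hardly ever share one. Independence is thus preserved up to a small error.

Finally, a vertex name has about $n$ bits, and we can afford about $\sqrt n$. We encode names as low-degree polynomials, of which a player supplies only a small part, called a sketch. A decoding lemma shows that almost all agreements between sketches are explained by a short list of polynomials. The deviator knows this list, and supplies short certificates that expose any false claim about its members. An exposed player loses outright. As the game needs only one loser, this enforcement costs nothing in the approximation parameter.

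\subsection{Related work}\label{subsec:related}

\paragraph{Hardness of approximate equilibria.}
The comparison between a small average payoff and a deviation payoff close to one follows~\cite{DLWZ26}. Their filtering rule relies on concentration over many players. We use concentration over many rounds instead. From Rubinstein~\cite{Rub16} we take the local form of \EOL{}, which we reprove in the form we need, and the use of a linear low-degree encoding of vertices. Our vector field is a variant of the construction of Hirsch, Papadimitriou, and Vavasis~\cite{HPV89}. Forcing a strategy to be spread out by letting an opponent name a subset goes back to Alth\"ofer~\cite{Alt94}; see also~\cite{BPR16}.

\paragraph{Repeated games and sparse equilibria.}
Borgs et al.~\cite{BCI10} use a third player to prove hardness for repeated games. Repeated three-player zero-sum games also underlie the lower bounds for sparse equilibria of Markov and extensive-form games~\cite{FGK23,AKSZ24,PR24}. Chen et al.~\cite{CDFGP26} encode such a game in normal form, at an accuracy that vanishes with the size of the game. Our encoding loses only an arbitrarily small constant.

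\paragraph{Agreement tests.}
The decoding lemma adapts the almost-transitivity argument of Raz and Safra~\cite{RS97}, which was applied to tensor codes in~\cite{BS06,CMS17}. We need a version for unknown distributions with bounded marginals, so we prove it in full. Having an opponent point to a local error, in place of a probabilistically checkable proof, is the principle of refereed games~\cite{FK97}.

\paragraph{Organization.}
Section~\ref{sec:reduction} defines the game and the recovery algorithm, and proves Theorem~\ref{thm:main} from lemmas stated there. Section~\ref{sec:deviation} analyzes the repeated game, and Section~\ref{sec:decoding} proves the decoding lemma. Section~\ref{sec:consequences} proves the corollaries and shows that the coefficient $2$ is optimal for symmetric games. The appendices construct the vector field and the local instance.

\section{Construction and recovery}\label{sec:reduction}

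Fix $k,\delta,\gamma$. Choose a positive rational $\delta_0\le\delta/(5k^2)$ and an integer $r\ge1$ with $1/(4r+2)<\gamma$, and put $d=2r+1$. Constants implicit in $O(\cdot)$ may depend on these parameters, but not on the instance or on any distribution. We assume that $n$ is sufficiently large and that $0$ is not a solution, since other instances can be solved directly.

\subsection{Tracks and scores}\label{subsec:tracks}

A \emph{track} is a finite directed graph $G$ with a root $o$, satisfying three conditions. Every vertex has at most one successor and at most one predecessor. The root has a successor and no predecessor. Every directed cycle has length at least four.

A vertex is \emph{regular} if it is the root or has both a successor and a predecessor. Distances in $G$ ignore directions. An \emph{embedding} of one track in another is an injective map that preserves the root and the edges. Define
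\[
 X(G)=\{x\in\mathbb R_{\ge0}^{V(G)}:\|x\|_1\le1\}.
\]
An embedding $\iota$ carries $x$ to a vector $\iota x$, extended by zeros. Unmarked norms are Euclidean.

\begin{lemma}[A field that vanishes only near irregular vertices]\label{lem:field}
There is an integer $\Lambda\ge1$ and, for every track $G$, a map $f_G:X(G)\to X(G)$ such that $F_G(x)=f_G(x)-x$ is $\Lambda$-Lipschitz. The map is exactly computable on rational inputs and has the following properties.
\begin{enumerate}[label=\textnormal{(\alph*)},leftmargin=*]
\item If $\iota$ embeds $G$ in $G'$ and $x$ is supported on regular vertices of $G$, then $f_{G'}(\iota x)=\iota f_G(x)$.
\item Let $Z$ be the set of vertices within distance two of $\{o\}\cup\{v:x(v)\ge1/8\}$. Then $f_G(x)$ is supported on $Z$. If all vertices of $Z$ are regular, then $\|F_G(x)\|\ge1/128$.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:field}. Put $\theta=1/(4\Lambda)$, write $F=F_G$, and define
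\begin{equation}\label{eq:score}
 \begin{aligned}
 \Phi(x,y)&=-\|x-y\|^2+\theta\langle x-y,F(x)+F(y)\rangle,\\
 \score(x;y,z)&=\Phi(x,y)+\Phi(x,z)+2\|y-z\|^2.
 \end{aligned}
\end{equation}
Since $\Phi(x,y)+\Phi(y,x)=-2\|x-y\|^2$, the three scores of $x,y,z$ sum to zero. Since $X(G)$ has diameter at most $\sqrt2$, we have $|\Phi|\le3$, and every score lies in $[-10,10]$.

\begin{lemma}[Advantage in one round]\label{lem:round}
There are absolute constants $\alpha\in(0,1)$ and $s\in\mathbb N$ with the following property. Let $y,z$ be independent random elements of $X(G)$, put $\bar x=(\E y+\E z)/2$, and let $Z$ be the set of vertices within distance two of $\{o\}\cup\{v:\bar x(v)\ge1/s\}$. If all vertices of $Z$ are regular, then some $x\in X(G)$, supported on $Z$ and with entries in $\frac1s\mathbb Z$, satisfies $\E\score(x;y,z)\ge\alpha$.
\end{lemma}

The proof is in Section~\ref{subsec:one-round}.

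\subsection{The chart game}\label{subsec:chart}

We define an auxiliary three-player game of constant size, which does not depend on the instance. Choose the number $T$ of rounds and a rational $\kappa>0$ so that
\begin{equation}\label{eq:T}
 \frac{10}{\alpha\sqrt T}+3\kappa T+\frac{71\kappa}{\alpha}\le\delta_0.
\end{equation}
Starting from $D_0=2$ and $M_0=1$, define for $t=1,\ldots,T$
\begin{equation}\label{eq:scales}
 E_t=D_{t-1}+3sM_{t-1},\qquad J_t=\lceil2E_t/\kappa\rceil,\qquad
 D_{t,j}=E_tJ_t^{\,j}\quad(0\le j\le J_t),\qquad D_t=D_{t,J_t}.
\end{equation}
Here $M_t$ is the number of possible views after round $t$, defined below. It depends only on the parameters of rounds $1,\ldots,t$, so the recursion is well defined. Put $D=D_T$.

A \emph{chart} is a track $G$ whose vertex set is a subset of $[D]=\{1,\ldots,D\}$, with root $1$ and an edge $1\to2$. Let $G[E]$ be the track induced on its vertices in $[E]$. Each player holds a chart. The three charts come with a \emph{pattern}, which is an equivalence relation on the disjoint union of their vertex sets such that no class contains two vertices of the same chart.

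A referee seats the players in one of the two cyclic orders, chosen uniformly. Each player refers to its opponents as the next and the previous player. Round $t$ has three steps.
\begin{enumerate}[leftmargin=*]
\item Each player, holding a chart $G$, announces $G[E_t]$ and a \emph{move} $x\in X(G[E_t])$. The move has entries in $\frac1s\mathbb Z$ and is supported on regular vertices of $G[E_t]$.
\item The referee computes $F(x)$ for each move in the track announced with it. It then identifies equivalent vertices and assigns scores by~\eqref{eq:score}.
\item The referee draws a uniform \emph{scale} $j\in[J_t]$. Each player learns $j$ and the three announcements. For each opponent, it also learns all equivalent pairs that consist of one of its own vertices in $[D_{t,j}]$ and one of that opponent's vertices in $[E_t]$.
\end{enumerate}
A player's \emph{view} after round $t$ is the list of what it has learned in rounds $1,\ldots,t$. A \emph{plan} consists of a chart and a round-$t$ move for every $t$ and every possible view after round $t-1$. There are constantly many plans.

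Given three plans and a pattern, let $W_i$ be the probability, over the referee's choices, that player $i$ has a positive total score. For every pattern, the scores in a round sum to zero and lie in $[-10,10]$. Hence
\begin{equation}\label{eq:two}
 W_1+W_2+W_3\le2.
\end{equation}

A plan is \emph{placed} in a track $\Gamma'$ by choosing an embedding of its chart in $\Gamma'$. Three placed plans $a,b,c$ determine a pattern, in which vertices are equivalent when their images are equal. Write $W(a;b,c)$ for the resulting value of $W_i$ for the holder of $a$.

\begin{lemma}[Deviation in the chart game]\label{lem:deviation}
There is a constant $\tau>0$, depending only on $\delta_0$, with the following property. Let $\mu$ be a distribution on plans placed in a track $\Gamma'$. Call a vertex \emph{popular} if it lies in the image of a plan drawn from $\mu$ with probability at least $\tau$. Suppose that every vertex within distance two of a popular vertex is regular. Then there is a placed plan $a$, whose image lies within distance three of the popular vertices, such that
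\[
 \E_{(b,c)\sim\mu\times\mu}W(a;b,c)\ge1-\delta_0.
\]
\end{lemma}

The proof is in Section~\ref{subsec:many-rounds}.

\subsection{The local instance and its sketches}\label{subsec:sketches}

\begin{lemma}[Local form of \EOL{}; cf.\ {\cite[Section~5]{Rub16}}]\label{lem:local}
The instance determines a track $\Gamma$ with $V(\Gamma)\subseteq\{0,1\}^m$, where $m=O(n)$, with the following properties.
\begin{enumerate}[label=\textnormal{(\alph*)},leftmargin=*]
\item The root $o$ is computable in polynomial time, and every irregular vertex yields a solution in polynomial time.
\item A string is a vertex if and only if it passes each of polynomially many \emph{membership tests}.
\item Given a vertex $v$, a \emph{step procedure} reports whether $v$ has a successor $v^+$ and a predecessor $v^-$, and outputs the differences $v^\pm-v$ for those that exist.
\end{enumerate}
On every input, the tests and the step procedure run in polynomial time and read $O(\log n)$ positions.
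\end{lemma}

The proof is in Appendix~\ref{app:local}. By padding with zeros and testing the padding, assume that $m=h^d$ for an integer $h$. Let $q$ be a prime with $h\lceil\log n\rceil\le q\le2h\lceil\log n\rceil$, and put
\[
 \F=\F_q,\qquad \beta=h/q=\Theta(1/\log n).
\]
From now on, \emph{polynomial} means a polynomial over $\F$ of degree less than $h$ in each variable. Let $\cP$ be the set of polynomials on $\F^d$. We identify each member of $\cP$ with its string of values on the \emph{positions} $\{0,\ldots,h-1\}^d$. This identification is linear and makes $V(\Gamma)$ a subset of $\cP$. We add a membership test for each position that rejects values outside $\{0,1\}$, so that Lemma~\ref{lem:local}(b) holds on all of $\cP$.

A \emph{$j$-flat} is a subset of $\F^d$ obtained by fixing $d-j$ coordinates. A \emph{$j$-sketch} consists of a \emph{center} $p\in\F^d$ and a function on the union of the $j$-flats through $p$ that is a polynomial on each of them. A \emph{sketch} is an $(r+1)$-sketch. Its domain is the set of points that agree with $p$ in at least $r$ coordinates. Write $Q|_p$ for the sketch with center $p$ obtained by restricting $Q\in\cP$. Two partial functions on $\F^d$ are \emph{consistent}, written $\omega\sim\omega'$, if they agree wherever both are defined.

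Put $K_0=\lceil2\binom dr/\delta_0\rceil$ and $K=DK_0$. A measure $\rho$ on $j$-sketches is \emph{spread} if
\begin{equation}\label{eq:spread}
 \rho\{\text{the center $p$ has }p_I=z\}\le Kq^{-|I|}
\end{equation}
for every set $I$ of $r$ coordinates and every $z\in\F^I$. Summation extends~\eqref{eq:spread} to all $|I|\le r$. In particular, the total mass is at most $K$.

Substituting uniform values for $r$ variables of a nonzero polynomial makes it identically zero with probability at most $r\beta$. This gives the following fact.
\begin{equation}\label{eq:distance}
 \parbox{0.86\textwidth}{For two distinct polynomials on a flat of dimension at least $r$, the sketches consistent with both have mass $O(\beta)$ under any spread measure.}
\end{equation}
Indeed, the difference of the polynomials must vanish when $r$ chosen free coordinates of the flat are set to those of the center.

\begin{lemma}[Decoding]\label{lem:decoding}
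From a spread measure $\rho$ on sketches, one can compute in polynomial time a list $\cL\subseteq\cP$ of size $O(\beta^{-1/4})$ such that, for every spread measure $\rho'$ on sketches,
\[
 (\rho\times\rho')\{(\omega,\omega'):\omega\sim\omega',\text{ but no member of $\cL$ is consistent with both}\}=O(\beta^{1/8}).
\]
\end{lemma}

The proof is in Section~\ref{sec:decoding}.

\subsection{The constructed game}\label{subsec:game}

For a position $i$, let $A_i$ be the $r$-flat through $i$ whose first $r$ coordinates are free. A \emph{reading} lists $O(\log n)$ distinct positions $i$, each with a polynomial $\varphi_i$ on $A_i$. It \emph{asserts} the value $\varphi_i(i)$ at position $i$. It \emph{applies} to a sketch if every $\varphi_i$ is consistent with that sketch.

The \emph{true reading} of $Q\in\cP$ takes each $\varphi_i$ to be the restriction of $Q$. If $Q\notin V(\Gamma)$, it lists the positions read by a membership test that rejects $Q$. If $Q\in V(\Gamma)$, it lists the positions read by the step procedure.

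\paragraph{Actions.}
An action has four parts.
\begin{enumerate}[leftmargin=*]
\item A plan for the chart game, with chart $G$.
\item A center $p$ and distinct sketches $\omega_v$ with center $p$, one for each $v\in V(G)$, such that $\omega_1=o|_p$.
\item For each set $I$ of $r$ coordinates, a \emph{trap}, which is a subset of $\F^I$ of size at most $q^r/K_0$.
\item At most $\beta^{-1/2}$ readings.
\end{enumerate}
An action is described by $n^{(r+1)/d}(\log n)^{O(1)}=O(n^{1/2+\gamma})$ bits.

A trap for $I$ \emph{catches} an action with center $p$ if it contains $p_I$. A reading \emph{catches} the action if it applies to some $\omega_v$ and one of the following holds.
\begin{itemize}[leftmargin=*]
\item Some membership test, run on the asserted values, reads only listed positions and rejects.
\item The step procedure, run on the asserted values, reads only listed positions and contradicts the chart at $v$. This means that $v$ has a successor or predecessor $v'$ in $G$, and the procedure either reports no such neighbor or reports a difference $\Delta$ with $\omega_{v'}\ne\omega_v+\Delta|_p$.
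\end{itemize}

\paragraph{Payoffs.}
The winners among three actions are determined as follows.
\begin{enumerate}[leftmargin=*]
\item If some action is caught by a trap or reading of another, the winners are the actions that are not so caught.
\item Otherwise, declare vertices of different charts equivalent when their sketches are consistent. If this does not define a pattern, nobody wins.
\item If it defines a pattern, action $i$ wins exactly when $W_i>2/3$.
\end{enumerate}
In the $k$-player game $H$, a player has payoff one if it wins in every triple of players containing it, and zero otherwise.

\begin{proposition}\label{prop:game}
The game $H$ satisfies Theorem~\ref{thm:main}\textnormal{(i)}.
\end{proposition}

\begin{proof}
The rules do not refer to the players' identities, so $H$ is symmetric. No triple has three winners, by~\eqref{eq:two} in the last case and by definition in the other two. Three winners of $H$ would all win in their own triple, so $H$ has at most two. Each of the $2^{O(n^{1/2+\gamma})}$ entries of the table is computable in time polynomial in $n$.
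\end{proof}

\subsection{The recovery algorithm}\label{subsec:recovery}

Let $\mu$ be a distribution on actions. For each set $I$ of $r$ coordinates, define
\[
 B_I=\{z\in\F^I:\mu\{p_I=z\}>K_0q^{-r}\}.
\]
This set has at most $q^r/K_0$ elements, so it is a trap. Define a measure $\rho$ on sketches as follows: every action $b$ not caught by these traps contributes mass $\mu(b)$ to each of its at most $D$ sketches. Then $\rho$ is spread.

The algorithm computes the list $\cL$ of Lemma~\ref{lem:decoding} for $\rho$. It inspects all vertices of $\Gamma$ within distance $D+2$ of $(\cL\cap V(\Gamma))\cup\{o\}$. If one is irregular, it returns the corresponding solution. Otherwise it reports failure. All steps take polynomial time.

\subsection{Completion of the reduction}\label{subsec:completion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part~(i) is Proposition~\ref{prop:game}. For part~(ii), suppose that recovery fails on $\mu$. We construct an action with payoff at least $1-\delta$ against $\mu^{k-1}$.

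\paragraph{Classifying the opponents' actions.}
Let $\cL^+$ consist of $\cL$ and all vertices of $\Gamma$ within distance $D$ of $(\cL\cap V(\Gamma))\cup\{o\}$. Then $|\cL^+|=O(\beta^{-1/4})$, which is at most $\beta^{-1/2}$ for large $n$. The deviator uses the traps $B_I$ and the true readings of all members of $\cL^+$.

Consider an action not caught by these traps and readings. Call it \emph{ambiguous} if two distinct members of $\cL^+$ have the same sketch at its center, and \emph{clean} otherwise. The centers of untrapped actions satisfy~\eqref{eq:spread}. As in~\eqref{eq:distance}, ambiguous actions therefore have probability $O(|\cL^+|^2\beta)=o(1)$.

\paragraph{Placing the clean actions.}
Let $b$ be clean, with center $p$. Suppose that $\omega_v=Q|_p$ for a vertex $v$ of its chart and some $Q\in\cL^+$. The true reading of $Q$ applies to $\omega_v$ and does not catch $b$. Hence $Q\in V(\Gamma)$. Moreover, if $v$ has a successor or predecessor $v'$ in the chart, then $Q$ has a corresponding neighbor $Q'$ in $\Gamma$, and $\omega_{v'}=Q'|_p$.

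Call a connected component of the chart \emph{anchored} if one of its sketches is a restriction of a member of $\cL\cup\{o\}$. A component has at most $D$ vertices. Following its edges shows that every sketch in an anchored component is a restriction of a member of $\cL^+\cap V(\Gamma)$. This member is unique because $b$ is not ambiguous. The resulting map from the anchored components to $\Gamma$ preserves the root and the edges. It is injective because the sketches are distinct.

Form a track $\Gamma'$ by adding to $\Gamma$ a separate copy of every unanchored component of every clean action. Each clean action now determines a plan placed in $\Gamma'$.

\paragraph{Choosing the deviation.}
Suppose first that clean actions have probability at least $\delta_0$, and condition $\mu$ on them. A single clean action then has probability at most $K_0q^{-r}/\delta_0<\tau$. Thus no added vertex is popular, and all popular vertices lie in $\cL^+\cap V(\Gamma)$. Since recovery failed, every vertex within distance two of them is regular. Lemma~\ref{lem:deviation} gives a plan $a$ whose embedding $\iota$ has its image in $\Gamma$. By Markov's inequality,
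\begin{equation}\label{eq:clean}
 (\mu\times\mu)\{(b,c):b,c\text{ are clean and }W(a;b,c)\le2/3\}\le3\delta_0.
\end{equation}
If clean actions have probability below $\delta_0$, then~\eqref{eq:clean} holds for any plan $a$ placed in $\Gamma$.

Draw $p\in\F^d$ uniformly. Let $a_p$ consist of the plan $a$, the sketches $\iota(v)|_p$, and the traps and readings above. Its sketches are distinct except with probability $O(\beta)$. When they are not, we replace $a_p$ by an arbitrary action and count this as a loss.

\paragraph{Bounding the probability of losing.}
Draw $b,c\sim\mu$ independently of each other and of $p$. We exclude three further events.

The first is that $b$ or $c$ catches $a_p$. Their traps do so with probability at most $2\binom dr/K_0\le\delta_0$. A reading whose polynomials are all restrictions of $\iota(v)$ asserts true values, so it cannot catch $a_p$ at $v$. Any other reading applies to $\iota(v)|_p$ with probability $O(\beta)$, by~\eqref{eq:distance}. A union bound over vertices and readings gives $O(\beta^{1/2})$.

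The second is that $b$ or $c$ is ambiguous, or that the event in~\eqref{eq:clean} occurs. This has probability at most $3\delta_0+o(1)$.

The third is that $b,c$ are clean, but consistency of sketches differs from equality of images in $\Gamma'$ for some pair of vertices in different charts. Vertices with equal images always have consistent sketches. Either both sketches restrict the same vertex of $\Gamma$, or $b=c$ and the two sketches are identical. For the converse, apply Lemma~\ref{lem:decoding} with $\rho'=\rho$, and with $\rho'$ the law of $\iota(v)|_p$ for each $v$. Except with probability $o(1)$, every consistent pair consists of restrictions of some $Q\in\cL$. A vertex of a clean action with such a sketch has image $Q$. A vertex $v$ of $a_p$ with such a sketch has $\iota(v)=Q$, except with probability $O(|\cL|\beta)$ by~\eqref{eq:distance}. So the third event has probability $o(1)$.

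Suppose that none of these events occurs. If any action is caught, then $a_p$ wins. Otherwise $b$ and $c$ are clean, the sketches define the pattern of the placed plans, and $W(a;b,c)>2/3$. Again $a_p$ wins. Thus it loses in the triple with probability at most $4\delta_0+o(1)\le5\delta_0$.

A union bound over the $\binom{k-1}2$ triples gives $\E_pU(a_p;\mu^{k-1})\ge1-5k^2\delta_0\ge1-\delta$. Some value of $p$ attains this bound, which proves~(ii).
\end{proof}

\section{Analysis of the chart game}\label{sec:deviation}

We first prove the one-round advantage. We then accumulate it by comparing the chart game with a truncated version, in which the opponents are exactly independent given the deviator's view.

\subsection{One round}\label{subsec:one-round}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
Let $w$ equal $y$ or $z$ according to an independent fair coin. Then $\E w=\bar x$. Put $V=\E\|w-\bar x\|^2$. Independence and $\E z-\bar x=-(\E y-\bar x)$ give
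\[
 \E\|y-z\|^2=2V+2\|\E y-\bar x\|^2\ge2V.
\]
Hence every $x\in X(G)$ satisfies
\begin{equation}\label{eq:score-lower}
 \E\score(x;y,z)\ge2\,\E\Phi(x,w)+4V.
\end{equation}

Take $x^*=\bar x+\theta F(\bar x)=(1-\theta)\bar x+\theta f_G(\bar x)$, which lies in $X(G)$, and put $\phi=\theta\|F(\bar x)\|$. Then
\[
 \E\|x^*-w\|^2=\phi^2+V,\qquad
 \theta\,\E\langle x^*-w,2F(\bar x)\rangle=2\phi^2.
\]
We also have $\|x^*-w\|\le\phi+\|w-\bar x\|$ and
$\|F(x^*)+F(w)-2F(\bar x)\|\le\Lambda(\phi+\|w-\bar x\|)$. Since $\E(\phi+\|w-\bar x\|)^2\le2(\phi^2+V)$ and $\theta\Lambda=1/4$, we obtain
\[
 \E\Phi(x^*,w)\ge-(\phi^2+V)+2\phi^2-\tfrac12(\phi^2+V)=\tfrac12\phi^2-\tfrac32V.
\]
By~\eqref{eq:score-lower}, the expected score of $x^*$ is at least $\phi^2$. For $s\ge8$, Lemma~\ref{lem:field}(b) gives $\phi\ge\theta/128$. Set $\alpha=\frac12(\theta/128)^2$.

Obtain $x$ by rounding each entry of $x^*$ down to a multiple of $1/s$. The rounding errors are at most $1/s$ and sum to at most one, so $\|x-x^*\|\le s^{-1/2}$. The score is Lipschitz in its first argument with an absolute constant. For a sufficiently large absolute constant $s$, rounding therefore costs at most $\alpha$. Finally, $x(v)>0$ implies $\bar x(v)\ge1/s$ or $f_G(\bar x)(v)>0$. In either case $v\in Z$.
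\end{proof}

\subsection{Many rounds}\label{subsec:many-rounds}

\begin{proof}[Proof of Lemma~\ref{lem:deviation}]
Let $b$ and $c$ be the placed plans of the next and the previous player. In either seating, they are independent with law $\mu$. Set
\[
 \tau=\min_{1\le t\le T}\min\Bigl\{2J_t^{-J_t},\ \frac{\kappa}{sM_{t-1}}\Bigr\}.
\]
We build $a$ round by round, assigning numbers from $[D]$ to vertices of $\Gamma'$. A vertex that already has a number keeps it, and some numbers may remain unused. The chart is the subgraph induced on the numbered vertices. The root, which is popular, receives number $1$, and its successor receives number $2$. Let $R_{t,j}$ be the set of vertices with numbers at most $D_{t,j}$.

\paragraph{The truncated game.}
We make one change to the rules. In round $t$ with scale $j$, a vertex of $b$ and a vertex of $c$ are treated as equivalent only if their common image lies in $R_{t,j}$. This applies to the scores and to what the players learn. Let $h_t$ be the deviator's view after round $t$ of this game, and let $Y_t\in[-10,10]$ be its score in that round.

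The view $h_t$ specifies which of the opponents' vertices in $[E_t]$ have images in $R_{t,j}$, and what those images are. This has two consequences. First, $Y_t$ is a function of $h_t$. Second, what $b$ learns in round $t$ is a function of $h_t$ and the placed plan $b$ alone, and likewise for $c$.

By induction on $t$, any event of the form $\{h_t=h\}$ is the intersection of a condition on the scales, a condition on $b$, and a condition on $c$. Indeed, given $h_{t-1}$ and the new scale, the announcement of $b$ and the equivalences between $b$ and $a$ depend only on $b$, and the same holds for $c$. It follows that the opponents' moves in round $t$, viewed in $X(\Gamma')$, are independent given $h_{t-1}$. The joint law of these moves and $h_{t-1}$ depends on $a$ only through the numbers up to $D_{t-1}$ and the moves before round $t$. We may therefore use it to define round $t$ of $a$.

\paragraph{Choosing the moves.}
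Call a value of $h_{t-1}$ \emph{rare} if its probability is below $\kappa/M_{t-1}$. The rare values have total probability at most $\kappa$. After a rare view, play the zero vector.

After any other view, apply Lemma~\ref{lem:round} in $\Gamma'$ to the conditional laws of the opponents' moves. If $\bar x(v)\ge1/s$, then one opponent has $v$ in its image with conditional probability at least $1/s$. The unconditional probability is at least $\kappa/(sM_{t-1})$, so $v$ is popular. The hypothesis of Lemma~\ref{lem:round} thus holds. It gives a move supported on at most $s$ regular vertices within distance two of the popular vertices.

Number the supports of all these moves and their neighbors, using numbers in $(D_{t-1},E_t]$. There are $3sM_{t-1}$ such numbers, which is enough. All these moves are then legal in round $t$.

\paragraph{Choosing the vertices to recognize.}
Write $J=J_t$. Let $w(v)$ be the probability that a plan drawn from $\mu$ maps one of its vertices in $[E_t]$ to $v$. Then $\sum_vw(v)\le E_t$. For $j=1,\ldots,J$, number all vertices with $w(v)\ge2J^{-j}$, using numbers in $(D_{t,j-1},D_{t,j}]$. These vertices are popular. There are at most $D_{t,j}/2$ of them, so they fit. This completes round $t$ of the construction.

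Let $\mathcal B_t$ be the event that, for the scale $j$ drawn in round $t$, some $v\notin R_{t,j}$ is the image of a vertex in $[E_t]$ of one opponent and of a vertex in $[D_{t,j}]$ of the other. Such a vertex has $w(v)<2J^{-j}$. Consider the case where the vertex in $[E_t]$ belongs to $b$.

Given $c$ and $j$, there are at most $D_{t,j}$ candidates for $v$. Since $b$ is independent of both, those with $w(v)<2J^{-j-1}$ contribute probability at most $2D_{t,j}J^{-j-1}=2E_t/J\le\kappa$. The remaining candidates have $w(v)\in[2J^{-j-1},2J^{-j})$. These intervals are disjoint for different $j$, so the total weight of such vertices, averaged over $j$, is at most $E_t/J\le\kappa/2$. Adding the case with $b$ and $c$ exchanged gives
\begin{equation}\label{eq:bad}
 \Prb[\mathcal B_t]\le3\kappa.
\end{equation}

\paragraph{Summing over the rounds.}
Outside $\mathcal B_t$, Lemma~\ref{lem:field}(a) shows that $Y_t$ equals the score of the three moves computed in $\Gamma'$. Put $\bar Y_t=\E[Y_t\mid h_{t-1}]$. If $h_{t-1}$ is not rare, then
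\[
 \bar Y_t\ge\alpha-20\,\Prb[\mathcal B_t\mid h_{t-1}].
\]
If it is rare, then $\alpha-\bar Y_t\le11$. By~\eqref{eq:bad}, $\E(\alpha-\bar Y_t)_+\le71\kappa$.

Since $Y_t$ is a function of $h_t$, the variables $Y_t-\bar Y_t$ are martingale differences. Each has variance at most $100$, so their sum has expected absolute value at most $10\sqrt T$. Therefore
\[
 \Prb\Bigl[\sum_tY_t\le0\Bigr]
 \le\frac{\E\bigl(\alpha T-\sum_tY_t\bigr)_+}{\alpha T}
 \le\frac{71\kappa}{\alpha}+\frac{10}{\alpha\sqrt T}.
\]
If no $\mathcal B_t$ occurs, the original and truncated games have the same views, moves and scores. By~\eqref{eq:bad} and~\eqref{eq:T}, the deviator's total score in the original game is positive with probability at least $1-\delta_0$.
\end{proof}

\section{Decoding the sketches}\label{sec:decoding}

We prove Lemma~\ref{lem:decoding} by raising the dimension of the sketches one step at a time. Put $\zeta=\beta^{1/4}$.

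\subsection{Decoding inside one flat}

Let $r+1\le j<d$, and let $\rho$ be a spread measure on $j$-sketches. Fix a $(j+1)$-flat $A$. Let $\nu=\nu_A$ be $q^{d-j-1}$ times the restriction of $\rho$ to the $j$-sketches centered in $A$. Since $d-j\le r$, equation~\eqref{eq:spread} shows that $\nu$ has total mass at most $K$, and that each free coordinate of the center takes any given value with mass at most $K/q$. Inside $A$, such a $j$-sketch is defined on the $j+1$ axis-parallel hyperplanes through its center.

\begin{lemma}\label{lem:flat}
One can compute in polynomial time a list $\cL_A$ of $O(1/\zeta)$ polynomials on $A$ such that the following holds for every spread measure $\rho'$ on sketches. Outside a set of pairs of $(\nu\times\rho')$-mass $O(\sqrt\zeta)$, if $\omega\sim\omega'$, then some member of $\cL_A$ is consistent with $\omega$, and every such member is consistent with $\omega'$.
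\end{lemma}

\begin{proof}
We use the following fact repeatedly.
\begin{equation}\label{eq:slice}
 \parbox{0.86\textwidth}{For two distinct polynomials on a flat $A'\subseteq A$ of positive dimension, the $j$-sketches consistent with both have $\nu$-mass at most $K\beta$.}
\end{equation}
To see this, fix a free coordinate of $A'$. The difference of the polynomials vanishes identically for fewer than $h$ values of that coordinate, and the center must take one of them.

Write $\omega\approx\tilde\omega$ if two $j$-sketches centered in $A$ agree at all points of $A$ where both are defined. If $\omega\not\approx\tilde\omega$, they restrict to distinct polynomials on the intersection of two hyperplanes of $A$. This is a flat of dimension at least $j-1\ge r$. By~\eqref{eq:slice} and~\eqref{eq:distance}, such a pair satisfies
\begin{equation}\label{eq:transitive}
 \nu\{\omega_0:\omega_0\approx\omega,\ \omega_0\approx\tilde\omega\}\le K\beta,\qquad
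 \rho'\{\omega':\omega'\sim\omega,\ \omega'\sim\tilde\omega\}=O(\beta).
\end{equation}

\paragraph{From a clique to a polynomial.}
Let $C$ be a set of pairwise $\approx$-related $j$-sketches with $\nu(C)>K\beta$. Their centers take more than $h$ values in each free coordinate. Choose one free coordinate, and $h$ members with distinct values in it. Interpolate a polynomial $Q$ on $A$ from their $h$ parallel hyperplanes.

On a hyperplane in any other direction, every member of $C$ agrees with $Q$ on $h$ parallel slices, and hence equals $Q$ there. Repeating this argument with $h$ members that have distinct values in a second coordinate handles the first direction. So all of $C$ is consistent with $Q$.

\paragraph{The list.}
For each $\omega_0$ in the support of $\nu$, define
\[
 N(\omega_0)=\{\omega:\omega\approx\omega_0\},\qquad
 C(\omega_0)=\bigl\{\omega\in N(\omega_0):\nu(N(\omega_0)\setminus N(\omega))\le\tfrac13\nu(N(\omega_0))\bigr\},
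\]
where $\omega$ ranges over the support. Suppose that $\nu(C(\omega_0))\ge\zeta$. Any two members of $C(\omega_0)$ then have common neighbors of mass at least $\zeta/3>K\beta$. By~\eqref{eq:transitive}, they are $\approx$-related. Hence $C(\omega_0)$ yields a polynomial. Let $\cL_A$ be the set of polynomials obtained in this way.

Each member of $\cL_A$ is consistent with mass at least $\zeta$. By~\eqref{eq:slice} and inclusion--exclusion, any $\ell$ distinct members satisfy $\ell\zeta-\ell^2K\beta\le K$. This fails for $\ell=\lceil2K/\zeta\rceil$ and large $n$. Thus $|\cL_A|=O(1/\zeta)$.

\paragraph{Sketches not explained by the list.}
Let $B$ be the set of $j$-sketches consistent with no member of $\cL_A$. Let $e(\omega_0)$ be the $(\nu\times\nu)$-mass of the pairs in $N(\omega_0)^2$ that are not $\approx$-related. By~\eqref{eq:transitive}, $\int e\,d\nu\le K^3\beta$.

If $\nu(N(\omega_0))\ge\zeta$, then Markov's inequality gives $\nu(N(\omega_0)\setminus C(\omega_0))\le3e(\omega_0)/\zeta$. The set $C(\omega_0)$ either has mass below $\zeta$ or is disjoint from $B$. In all cases, $\nu(N(\omega_0)\cap B)\le\zeta+3e(\omega_0)/\zeta$. Integrating over $\omega_0$ shows that the $\approx$-related pairs in $B^2$ have mass $O(\zeta)$. For the other pairs in $B^2$, use the second bound in~\eqref{eq:transitive}. We obtain
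\[
 \int\nu\{\omega\in B:\omega\sim\omega'\}^2\,d\rho'(\omega')
 =\iint_{B^2}\rho'\{\omega':\omega'\sim\omega,\ \omega'\sim\tilde\omega\}\,d\nu(\omega)\,d\nu(\tilde\omega)=O(\zeta).
\]
By Cauchy--Schwarz, the pairs $\omega\sim\omega'$ with $\omega\in B$ have mass $O(\sqrt\zeta)$.

\paragraph{Consistency with the second sketch.}
Fix $Q\in\cL_A$ and a sketch $\omega'$ inconsistent with $Q$. They differ on the intersection of $A$ with an $(r+1)$-flat. This intersection is a flat of dimension at least $j+1-r>0$. By~\eqref{eq:slice}, the $j$-sketches consistent with both $Q$ and $\omega'$ have $\nu$-mass at most $K\beta$. Summing over $Q$ and integrating over $\omega'$ gives mass $O(\beta/\zeta)$.
\end{proof}

\subsection{From flats to global polynomials}

\begin{proof}[Proof of Lemma~\ref{lem:decoding}]
Consider a spread measure $\rho$ on $j$-sketches, where $r+1\le j<d$. We define a partial map $\omega\mapsto\omega^+$ on its support. For every $(j+1)$-flat $A$ through the center of $\omega$, choose the first member of $\cL_A$ consistent with $\omega$. If some flat has no such member, leave $\omega^+$ undefined. Two distinct such flats intersect inside the domain of $\omega$. The chosen polynomials therefore form a $(j+1)$-sketch $\omega^+$ that extends $\omega$ and has the same center.

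For each choice of $d-j-1$ fixed coordinates, $\rho$ is the average of $\nu_A$ over the corresponding parallel flats $A$. Averaging Lemma~\ref{lem:flat} over these flats, and summing over the constantly many choices, gives
\[
 (\rho\times\rho')\{\omega\sim\omega',\text{ but $\omega^+$ is undefined or }\omega^+\not\sim\omega'\}=O(\sqrt\zeta).
\]
The map does not depend on $\rho'$, and the image of $\rho$ under it is again spread.

Apply this step for $j=r+1,\ldots,d-1$, and let $\cL$ be the list for $A=\F^d$ in the last step. Outside mass $O(\sqrt\zeta)=O(\beta^{1/8})$, the first sketch of a consistent pair extends to a member of $\cL$ that is consistent with the second. There are polynomially many flats, and the support never grows, so the computation takes polynomial time.
\end{proof}

\section{Running-time lower bounds and further consequences}\label{sec:consequences}

We first transfer the deviation from $\mu^{k-1}$ to general profiles and prove the three corollaries. We then compare the lower bound with an algorithm for symmetric games.

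\subsection{The PPAD-ETH consequences}

\begin{lemma}[Deviation against sparse distributions]\label{lem:transfer}
Fix $k\ge3$, $L\ge1$ and $\chi\in(0,1)$, and construct $H$ with a sufficiently small $\delta=\delta(k,L,\chi)$. Let $\pi$ be an $L$-sparse distribution on pure profiles, and let $\mu$ be the average of its $k$ marginals. If recovery fails on $\mu$, then every player $i$ has an action with payoff at least $1-\chi$ against $\pi_{-i}$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:main}, some action $a$ loses against $\mu^{k-1}$ with probability at most $\delta$. Write $\pi=\sum_{\ell=1}^Lw_\ell\bigotimes_j\sigma_j^\ell$. The components with $w_\ell<\chi/(2L)$ have total weight at most $\chi/2$. In every other component, $\sigma^\ell_j\le(2kL/\chi)\mu$ pointwise for all $j$. Thus $a$ loses against $\pi_{-i}$ with probability at most $\chi/2+(2kL/\chi)^{k-1}\delta$, which is at most $\chi$ for small $\delta$.
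\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:ane}, \ref{cor:sum} and~\ref{cor:sparse}]
In each case we first show that recovery succeeds on every valid output.

For Corollary~\ref{cor:ane}, put $g=\lceil(1-\eta)k\rceil$ and choose $\chi$ with $g(1-\eps-\chi)>2$. At a weak ANE, at least $g$ players can gain at most $\eps$. If recovery failed, Lemma~\ref{lem:transfer} with $L=1$ would give each of them payoff at least $1-\eps-\chi$. This is impossible, since the total payoff is at most two. Ordinary ANE is the case $\eta=0$. The same argument with $g=k$ and general $L$ applies to Corollary~\ref{cor:sparse}.

For Corollary~\ref{cor:sum}, a symmetric profile pays every player $c/k$, so it is a $(1-c/k)$-ANE. For hardness, modify $H$ as follows. At a profile with $w\le2$ winners, pay every other player $(c-w)/(k-w)\in[0,1]$. The new game is symmetric, its payoffs sum to $c$, and no payoff has decreased. Choose $\chi$ with $k(1-\eps-\chi)>c$ and argue as before.

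Now suppose that one of these problems has an algorithm with running time $N^{O((\log N)^{1-\xi})}$. Take $\gamma=\xi/4$. Since $\log N=O(n^{1/2+\gamma})$, construction, this algorithm and recovery together solve \EOL{} in time
\[
 2^{O(n^{(1/2+\xi/4)(2-\xi)})}=2^{O(n^{1-\xi^2/4})}.
\]
This contradicts PPAD-ETH.
\end{proof}

\subsection{The coefficient two is optimal for symmetric games}

The algorithms of~\cite{BGR08,HRS08} arrange that, in each outcome, one player is responding to the others. A minimax step lets a response tolerate one unforeseen opponent, a feature also exploited in~\cite{TDF26}. In symmetric games this gives an elementary complement to our lower bound.

\begin{proposition}\label{prop:upper}
For every fixed $k\ge3$, a $(1-2/k+13/k^2)$-ANE of a symmetric $k$-player game can be found in polynomial time.
\end{proposition}

\begin{proof}
The claim is trivial for $k\le6$, so let $k\ge7$. Write $\bar U=1-U$ for the loss, and start with any strategy $\sigma_0$. For $t=1,\ldots,k^3-1$, let $\mu_t$ be the average of $\sigma_0,\ldots,\sigma_{t-1}$. Solve the zero-sum game in which the minimizer chooses $a$, the maximizer chooses $b$, and the outcome is
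\[
 \bar U(a;\mu_t^{k-1})+\bar U(a;b,\mu_t^{k-2}).
\]

Suppose that the value is at least $6/k$. Let $\nu$ be optimal for the maximizer, and put $\mu'=(1-1/k)\mu_t+\nu/k$. Among $k-1$ draws from $\mu'$, the events that none and that exactly one comes from $\nu$ each have probability $(1-1/k)^{k-1}\ge1/3$. Every action therefore has loss at least $2/k$ against $\mu'$. Return the profile in which everybody plays $\mu'$, which is a $(1-2/k)$-ANE. If the value is below $6/k$, let $\sigma_t$ be optimal for the minimizer and continue.

If the loop finishes, let every player draw an independent uniform index $t\in\{0,\ldots,k^3-1\}$ and play $\sigma_t$. Condition on a player having index $t$ and at most one opponent having index at least $t$. The remaining opponents then play $\mu_t$ independently, so the player's expected payoff is at least $1-6/k$. When all indices are distinct, which has probability at least $1-1/(2k)$, two players are in this situation. By symmetry, every player has payoff at least
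\[
 \frac2k\Bigl(1-\frac1{2k}\Bigr)\Bigl(1-\frac6k\Bigr)\ge\frac2k-\frac{13}{k^2}.
\]
The algorithm solves constantly many linear programs.
\end{proof}

Under PPAD-ETH, the threshold for symmetric $k$-player games is thus $1-2/k+O(1/k^2)$. Our results do not determine the exact threshold for general games at a given $k$, and they give no new bound for bimatrix games.

\appendix
\section*{Appendix}

\section{Construction of the vector field}\label{app:field}

\begin{proof}[Proof of Lemma~\ref{lem:field}]
Regard the edges of $G$ as unit intervals. Identify a vertex $v$ with the unit vector $e_v$, and the point at distance $a$ from $u$ on an edge $u\to v$ with $(1-a)e_u+ae_v$. For such a point $y$ and $a\in[-1,1]$, let $y\oplus a$ be the point reached by moving forward a signed distance $a$, stopping early if the path ends. Let $\cC$ be the set of vectors in $X(G)$ supported on one vertex or one edge. Every nonzero $z\in\cC$ has the form $z=py$, where $p=\|z\|_1$ and $y$ is a point of $G$.

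\paragraph{Definition.}
Define $g:\cC\to\cC$ by
\[
 g(z)=
 \begin{cases}
 (1-4p+4z(o))\,e_o,&0\le p\le\frac14,\\[2pt]
 \max\{4p-1,\,y(o)\}\cdot(y\oplus(-1)),&\frac14\le p\le\frac12,\\[2pt]
 y\oplus(4p-3),&\frac12\le p\le1.
 \end{cases}
\]
The cases agree at $p=1/2$. They also agree at $p=1/4$, because $y(o)>0$ implies $y\oplus(-1)=e_o$.

For $x\in X(G)$, let $t(x)$ be the maximum of $\min\{x(u),x(v)\}$ over distinct nonadjacent vertices $u,v$, or zero if there are none. Put $\trim(x)=(x-t(x))_+$, coordinatewise. The support of $\trim(x)$ consists of pairwise adjacent vertices. A track has no triangle, so $\trim(x)\in\cC$. The map $\trim$ fixes $\cC$ and is $2$-Lipschitz in the maximum norm. Define
\[
 f_G(x)=g(\trim(x)).
\]

\paragraph{Lipschitz bound and locality.}
On the vectors supported on a given edge or vertex, $g$ is Lipschitz in $\ell_1$ with an absolute constant. Indeed, it is affine for $p\le1/4$. For $p\ge1/4$, both $p$ and $y$ are Lipschitz in $z$, and $y\oplus a$ is Lipschitz in $(y,a)$.

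For arbitrary $z,z'\in\cC$, pass through their coordinatewise minimum $z\wedge z'$. Its support is contained in both supports, and $\|z-z\wedge z'\|_1+\|z'-z\wedge z'\|_1=\|z-z'\|_1$. So $g$ is Lipschitz on all of $\cC$. Vectors in $\cC$ have at most two nonzero entries, which gives $\|\trim(x)-\trim(x')\|_1\le8\|x-x'\|$. This proves the existence of $\Lambda$.

The value $f_G(x)$ depends only on $x$, the root, and the edges meeting the support of $x$. If that support is regular, an embedding in a larger track cannot add such edges. This proves~(a).

Let $z=\trim(x)$ have mass $p$. If $p\le1/4$, then $g(z)$ is supported on $o$. If $p\ge1/4$, some vertex has $x(v)\ge z(v)\ge1/8$, and both $z$ and $g(z)$ are supported within distance two of it. This proves the first part of~(b).

\paragraph{Displacement.}
Suppose that all vertices of $Z$ are regular. We show that $\|g(z)-z\|_1\ge1/16$.

If $p\le1/4$, put $w=p-z(o)$. Then
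\[
 \|g(z)-z\|_1=|1-4w-z(o)|+w\ge\tfrac14(1-4w-z(o))+w\ge\tfrac3{16}.
\]

If $p\ge1/4$, the support of $y$ is regular. Thus $y\oplus1$ moves each entry of $y$ to the successor vertex, and $\|(y\oplus1)-y\|_1\ge1$. Likewise $\|(y\oplus(-1))-y\|_1\ge1$ when $y(o)=0$. When $y(o)>0$, this distance is $2(1-y(o))$.

For $1/4\le p\le1/2$, put $c=\max\{4p-1,y(o)\}$. Comparing masses gives $\|g(z)-z\|_1\ge|c-p|$, which is at least $1/4$ if $y(o)\ge3/4$. Otherwise $\|(y\oplus(-1))-y\|_1\ge1/2$, so also $\|g(z)-z\|_1\ge p/2-|c-p|$. The average of the two bounds is $p/4\ge1/16$.

For $p\ge1/2$, comparing masses gives $\|g(z)-z\|_1\ge1-p$, so we may assume $p\ge15/16$. Then $g(z)$ is within $\ell_1$-distance $1/2$ of $y\oplus1$, and $z$ is within $1/16$ of $y$. Hence $\|g(z)-z\|_1\ge7/16$.

Finally, $\trim(f_G(x))=g(z)$, so
\[
 \tfrac1{16}\le\|\trim(f_G(x))-\trim(x)\|_1\le8\|f_G(x)-x\|.\qedhere
\]
\end{proof}

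\section{Construction of the local instance}\label{app:local}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Draw an edge $u\to v$ when $u\ne v$, $S(u)=v$ and $P(v)=u$. The string $0$ has no incoming edge, and it has an outgoing edge because it is not a solution. Every other string with exactly one incident edge is a solution.

Split each nonisolated string $u$ into two \emph{nodes} joined by an edge $(u,0)\to(u,1)$, and replace each edge $u\to v$ by $(u,1)\to(v,0)$. Call the last bit of a node its \emph{side}. Every edge changes the side. There is a fan-in-two circuit with $w=O(n)$ wires that, given a node $z$, outputs flags saying whether $z$ has a successor and a predecessor, together with their names. Let $\operatorname{tr}(z)\in\{0,1\}^w$ list its wire values in topological order, inputs first.

A string of $\Gamma$ has a header $(\ell,i)$, with $\ell\in\{0,1\}$ and $0\le i<2w$, and two registers of $w$ bits, indexed by $0$ and $1$. For every edge $z\to z'$ with $z$ on side $\ell$, and every $i$, there is a vertex $[z,i]$ with header $(\ell,i)$ and the following contents.
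\begin{itemize}[leftmargin=*]
\item If $i\le w$, register $\ell$ holds $\operatorname{tr}(z)$. The other register holds the first $i$ bits of $\operatorname{tr}(z')$, followed by zeros.
\item If $i>w$, register $1-\ell$ holds $\operatorname{tr}(z')$. The other register holds the first $2w-i$ bits of $\operatorname{tr}(z)$, followed by zeros.
\end{itemize}
The header and the complete transcript determine $z$, so these strings are distinct. The edges are $[z,i]\to[z,i+1]$ for $i<2w-1$, and $[z,2w-1]\to[z',0]$ when $z'$ has a successor. The root is $[(0,0),0]$. Every cycle has length at least $4w$, so $\Gamma$ is a track. An irregular vertex displays a node other than $(0,0)$ with exactly one incident edge, and hence a solution. This proves~(a).

Each membership test reads the header, checks that it is in range, and verifies one of the following conditions on at most three further bits. In the register that should be complete, every gate is evaluated correctly, the side bit is correct, and the flag for the required neighbor is set. In the other register, every written input bit equals the corresponding bit of the neighbor's name in the complete register, every written gate is evaluated correctly, and every unwritten bit is zero. Together these conditions characterize $V(\Gamma)$, which proves~(b).

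A step in either direction changes the header and writes or erases one register bit. That bit is already present, or is a bit of a name in the complete register, or is a gate value determined by two earlier bits. The step exists unless it leaves the range $0\le i<2w$, in which case one flag decides. The header has $O(\log n)$ bits, which proves~(c).
\end{proof}

\end{document}
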